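\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Cb}{\mathbb C}
\newcommand{\Nb}{\mathbb N}
\newcommand{\kk}{\mathfrak k}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\End}{\operatorname{End}}

\title[Linear extension of Gelfand transforms]
{Linear extension of Gelfand transforms\\ on nilpotent groups,\\ with the sharp loss on $N_{3,2}$}
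\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(K\ltimes N,K)$ be any Gelfand pair with $N$ nilpotent, its spectrum being embedded in $\Rb^q$. We construct a single linear operator that extends Gelfand transforms to $\Rb^q$, is continuous between the Schwartz spaces, and yields $k$ derivatives from $sk$ moments, where $s$ depends only on the pair. For $SO(3)$ acting on the free two-step group $N_{3,2}$, we prove that $4k$ moments suffice and that no smaller number does.
\end{abstract}

\maketitle

\section{Introduction}

Consider a connected, simply connected nilpotent Lie group $N$ and a compact group $K$ of automorphisms such that ${L^1(N)}^K$ is commutative. Choose formally self-adjoint generators $\Dc=(D_1,\dots,D_q)$ of the algebra of left-invariant, $K$-invariant differential operators. Their eigenvalues identify the Gelfand spectrum with a closed set $\Sigma\subset\Rb^q$ \cite{FeR}. If $\phi_\xi$ is the bounded spherical function with eigenvalues $\xi$, the Gelfand transform is
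$$
\Gc F(\xi)=\int_N F\,\bar\phi_\xi,\qquad \xi\in\Sigma .
$$

Fischer and Ricci \cite{FR} conjectured that $\Gc$ is an isomorphism of ${\Sc(N)}^K$ onto the space $\Sc(\Sigma)$ of restrictions of Schwartz functions, and proved this for $(SO(3)\ltimes N_{3,2},SO(3))$. Heisenberg groups had been treated by Astengo, Di Blasio and Ricci \cite{ADR1,ADR2}. Fischer, Ricci and Yakimova went on to rank-one actions on the centre \cite{FRY1} and to the pairs satisfying Vinberg's condition \cite{FRY2,FRY3}.

These theorems produce a class in a quotient space. An extension with a controlled seminorm is chosen only after that seminorm has been fixed, and the number of moments it requires is not estimated. For abelian $N$ more is true, as is stressed in \cite[Section~2]{FRY1}: the theorems of Schwarz and Mather \cite{Sch,Mat} give a continuous linear extension operator. In that setting finite differentiability has also been studied \cite{Bar,Rum}. This suggests the question:
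\begin{center}
\textit{can $\Gc F$ be extended linearly in $F$,\\ and how many moments of $F$ does each derivative cost?}
\end{center}

Theorem~\ref{thm_main} gives, for every nilpotent Gelfand pair, a linear extension operator for which the cost is linear in the number of derivatives. The conjectured isomorphism is a consequence, and no known case of it is used. Theorem~\ref{thm_sharp} determines the cost exactly for the pair of \cite{FR}: it is four moments per derivative. We do not determine the optimal cost for a general pair.

For $F$ supported in a ball of radius $R$, we approximate $\Gc F$ by bounded holomorphic functions on balls of radius $R^{-s}$, and remove the error by a Neumann series. The approximations are Taylor polynomials, in the spirit of the developments of Geller \cite{Gel} and of \cite{ADR2,FR}. As in \cite{FRY2,FRY3}, they are built on slices to the $K$-orbits. On $N_{3,2}$ the best radius comes from a sampling argument of the type introduced by Cartwright and by Duffin and Schaeffer \cite{DS}.

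Notation is fixed in Section~\ref{sec_spec} and the theorems are stated in Section~\ref{sec_results}. Section~\ref{sec_global} reduces them to a local property. Section~\ref{sec_tools} collects the tools with which this property is established in Section~\ref{sec_proof}. Section~\ref{sec_N32} deals with $N_{3,2}$. Three auxiliary lemmas are proved in the appendix.

\section{The Gelfand spectrum and the representations of $N$}
\label{sec_spec}

The group $N$ has step at most two \cite{BJR}. We identify it with its Lie algebra $\Nc=\Vc\oplus\Wc$, where $\Wc=[\Nc,\Nc]$. We identify $\Nc$ with its dual through a $K$-invariant inner product for which $\Vc\perp\Wc$. Points of the group are written $n=(x,y)$ and points of the dual $\ell=(v,\zeta)$. Define $J_\zeta$ by $\langle J_\zeta x,x'\rangle=\langle\zeta,[x,x']\rangle$, so that $\|J_\zeta\|\asymp|\zeta|$.

The dilations are $r\cdot(x,y)=(rx,r^2y)$, and $Q$ is the homogeneous dimension. Let $|n|_N\asymp|x|+|y|^{1/2}$ be the Carnot--Carath\'eodory norm and $B_R=\{|n|_N\le R\}$. The moments of $F$ are measured by the submultiplicative norms
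$$
\|F\|_{(m)}=\int_N(1+|n|_N)^m|F(n)|\,dn .
$$
We take $D_j$ homogeneous of degree $d_j$, with $D_1=L$ the sub-Laplacian. Then $\Sigma$ is stable under $r\cdot\xi=(r^{d_j}\xi_j)_j$. We put $|\xi|_\Dc=\sum_j|\xi_j|^{1/d_j}$ and $\Sigma_r=\{\xi\in\Sigma:\xi_1\le r\}$. Since $\xi_1>0$ on $\Sigma\setminus\{0\}$, each $\Sigma_r$ is compact.

Positive constants $C,c$ depend only on the pair and on $\Dc$, and may change from line to line. Any other dependence is shown by a subscript. The norm $\|P\|$ of a polynomial is its maximum modulus on the real unit ball. A function \emph{vanishes to order $M$} on a set if its derivatives of order $<M$ vanish there.

If $f$ is a Schwartz function or a polynomial on $\Rb^q$, let $\kappa_f$ be the convolution kernel of $f(\Dc)$, so that $\Gc\kappa_f=f$ on $\Sigma$. The map $f\mapsto\kappa_f$ is continuous from $\Sc(\Rb^q)$ to ${\Sc(N)}^K$ \cite[Proposition~3.3]{FR}. We need the following known quantitative form (see \cite{Hul,Mar}); a proof is recalled in the appendix.

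\begin{lem}\label{lem_hula}
There is $m_*\in\Nb$ such that $\|\kappa_f\|_{(m)}\le C_{m,X}\|f\|_{C^{m+m_*}}$ for all $m\in\Nb$ and all smooth $f$ supported in a given compact set $X$.
\end{lem}

The Fourier transform $\hat F(\ell)=\int F(n)e^{i\langle\ell,n\rangle}dn$ turns convolution into a product $\star$, which acts on each fibre $\Vc\times\{\zeta\}$ separately. On polynomials,
\begin{equation}\label{eq_star}
P\star P'(v,\zeta)=\exp\big(-\tfrac i2\langle J_\zeta\partial_v,\partial_{v'}\rangle\big)P(v,\zeta)P'(v',\zeta)\big|_{v'=v}.
\end{equation}
Every $P\in{\Pc(\Nc)}^K$ equals $\hat\kappa_g$ for some polynomial $g=P^\natural$, which we choose linearly in $P$.

A coadjoint orbit of $N$ has the form $O=\ell_O+Z$. Here $\ell_O=(\omega,\zeta_0)$, $J=J_{\zeta_0}$, $\omega\in\Rc=\ker J$ and $Z=\Vc\ominus\Rc$. The polar decomposition $J=I|J|$ makes $Z$ a Hermitian space. On its Fock space we have the Weyl operators $W(z)$, with $W(z)W(z')=e^{\frac i2\langle Iz,z'\rangle}W(z+z')$, and the Weyl quantisation $\Op(e^{i\langle\cdot,z\rangle})=W(z)$; see \cite{Fol}. The irreducible representation attached to $O$ is $\pi_O(n)=e^{i\langle\ell_O,n\rangle}W(|J|^{1/2}x)$, and
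\begin{equation}\label{eq_op}
\pi_O(F)=\int_NF(n)\pi_O(n)\,dn=\Op\big(z\mapsto\hat F(\ell_O+|J|^{1/2}z)\big).
\end{equation}
In particular, $\pi_O(F)=0$ if and only if $\hat F=0$ on $O$.

The stabiliser $K_O$ of $\ell_O$ acts on the Fock space without multiplicities. Each irreducible subspace $V$ determines a point $\xi(V)\in\Sigma$, and $\pi_O(F)$ acts on $V$ as the scalar $\Gc F(\xi(V))$ for every $K$-invariant $F$. We call $\Sigma(O)$ the set of these points. The sets $\Sigma(O)$ cover $\Sigma$ \cite{BJR}. Each $V$ consists of homogeneous polynomials of one degree $l$. If $\lambda_{\min}$ is the least positive eigenvalue of $|J|$, the spectrum of the harmonic oscillator gives
\begin{equation}\label{eq_osc}
\xi_1(V)\ge|\omega|^2+\|J\|+2l\lambda_{\min}.
\end{equation}

Finally, let $N_{3,2}=\Rb^3\times\Rb^3$ with bracket $x\wedge x'$, and $K=SO(3)$. As in \cite{FR}, we take
$$
\Dc=(L,\Delta,D)=\Big(-\sum X_j^2,\ -\sum Y_j^2,\ -\sum X_jY_j\Big),
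$$
of degrees $2,4,3$. The spectrum consists of the half-line $\Rb_+\times\{(0,0)\}$ and of the points $\xi=(\lambda(2l+1)+r^2,\lambda^2,\lambda r)$ with $\lambda>0$, $l\in\Nb$, $r\in\Rb$. At these points
\begin{equation}\label{eq_sph}
\phi_\xi(x,y)=\int_{S^2}e^{-i(\lambda y+rx)\cdot\theta}\,\Lc_l\big(\tfrac\lambda2|x\wedge\theta|^2\big)\,d\theta ,
\end{equation}
where $\Lc_l(u)=e^{-u/2}\sum_j\binom lj(-u)^j/j!$ and $d\theta$ has mass one. These functions are real.

\section{Results}
\label{sec_results}

\begin{thm}\label{thm_main}
For every nilpotent Gelfand pair there are an integer $s\ge1$ and a linear map $E:{L^1(N)}^K\to C(\Rb^q)$ such that $EF=\Gc F$ on $\Sigma$ and, for all $k,m\in\Nb$,
\begin{equation}\label{eq_main}
\sup_{|\alpha|\le k}\ \sup_{\xi\in\Rb^q}(1+|\xi|_\Dc)^{2m-sk}\,|\partial^\alpha EF(\xi)|
\le C_{k,m}\big(\|F\|_{(sk)}+\|L^mF\|_{(sk)}\big).
\end{equation}
In particular, $EF$ is of class $C^k$ as soon as $\|F\|_{(sk)}<\infty$.
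\end{thm}

\begin{cor}\label{cor_split}
The operator $E$ is continuous from ${\Sc(N)}^K$ to $\Sc(\Rb^q)$. Hence $\Gc:{\Sc(N)}^K\to\Sc(\Sigma)$ is an isomorphism, and the restriction map $\Sc(\Rb^q)\to\Sc(\Sigma)$ has the continuous linear right inverse $E\Gc^{-1}$.
\end{cor}

This follows from \eqref{eq_main} and the continuity of $f\mapsto\kappa_f$. The corollary passes to any other family of formally self-adjoint generators. Indeed, let $P:\Sigma\to\Sigma'$ and $P':\Sigma'\to\Sigma$ be the mutually inverse polynomial maps between the two spectra. It suffices to replace $EF$ by $EF(P'\xi')\,e^{-|\xi'-PP'\xi'|^2}$.

\begin{thm}\label{thm_sharp}
For $(SO(3)\ltimes N_{3,2},SO(3))$, Theorem~\ref{thm_main} holds with $s=4$.

If $k\ge1$ and $0\le a<4k$, there is a smooth $SO(3)$-invariant function $F$, all of whose left-invariant derivatives have finite norm $\|\cdot\|_{(a)}$, such that $\Gc F$ has no extension of class $C^k$ to $\Rb^3$.
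\end{thm}

Here $4$ is the largest degree of a generator, and one may expect $s=\max d_j$ to be admissible for every pair. We leave this open. In general our exponent comes from \L ojasiewicz inequalities and is not explicit.

Both extension results will be derived from the following local statement.

\medskip
\textbf{Property (H$_s$).}
\textit{There are $R_0,c,C$ such that, for every $R\ge R_0$ and $\eta\in\Sigma_2$, one can assign linearly to each $F\in{L^1(N)}^K$ supported in $B_R$ a holomorphic function $g$ on $\Omega=\{\xi\in\Cb^q:|\xi-\eta|<cR^{-s}\}$ with}
$$
\sup_\Omega|g|\le C\|F\|_1,\qquad
\sup_{\Sigma\cap\Omega}|g-\Gc F|\le C_MR^{-M}\|F\|_1\quad\textit{for all }M .
$$

\begin{prop}\label{prop_global}
If {\rm(H$_s$)} holds for an integer $s\ge1$, then Theorem~\ref{thm_main} holds with the same $s$.
\end{prop}

\section{From local to global extensions}
\label{sec_global}

We prove Proposition~\ref{prop_global} in three steps.

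\subsection{An approximate extension}
Let $F$ be supported in $B_R$, with $R\ge R_0$. Choose a maximal $\frac c4R^{-s}$-separated set $\{\eta_i\}$ in $\Sigma_2$. Choose functions $\theta_i$ supported within $\frac c2R^{-s}$ of $\eta_i$, with $\sum\theta_i=1$ on $\Sigma_2$ and $\sum_i|\partial^\alpha\theta_i|\le C_\alpha R^{s|\alpha|}$. Put $\mathsf T_RF=\sum\theta_ig_i$, where $g_i$ is given by (H$_s$) at $\eta_i$. This function is supported in a fixed compact set. By (H$_s$) and Cauchy's inequalities,
$$
\|\mathsf T_RF\|_{C^k}\le C_kR^{sk}\|F\|_1,\qquad
\sup_{\Sigma_2}|\mathsf T_RF-\Gc F|\le C_MR^{-M}\|F\|_1 .
$$

Fix $\chi\in C_c^\infty(\{\xi_1<2\})$ equal to $1$ on $\Sigma_1$, and set
$$
\mathsf S_RF=F*\kappa_\chi-\kappa_{\chi\mathsf T_RF}.
$$
Its Gelfand transform is $\chi(\Gc F-\mathsf T_RF)$. The Plancherel measure is finite on $\Sigma_2$, so $\|\mathsf S_RF\|_2\le C_MR^{-M}\|F\|_1$. Lemma~\ref{lem_hula} gives $\|\mathsf S_RF\|_{(m)}\le C_mR^{s(m+m_*)}\|F\|_1$. Splitting the integral at $|n|_N=R^{s+1}$, we obtain
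$$
\|\mathsf S_RF\|_{(m)}\le C_mR^{(s+1)(m+Q/2)}\|\mathsf S_RF\|_2+R^{-(s+1)m'}\|\mathsf S_RF\|_{(m+m')} .
$$
Taking $M$ and $m'$ large gives
\begin{equation}\label{eq_S}
\|\mathsf S_RF\|_{(m)}\le C_mR^{-1}\|F\|_1\qquad\text{for every }m .
\end{equation}

\subsection{Removing the error}
Let $R_j=2^jR_0$. Write any $F\in{L^1(N)}^K$ as $\sum F_j$, where $F_0$ is its part on $B_{R_0}$ and $F_j$ its part on $B_{R_j}\setminus B_{R_{j-1}}$. Put $\mathsf TF=\sum\mathsf T_{R_j}F_j$ and $\mathsf SF=\sum\mathsf S_{R_j}F_j$. Then
$$
\|\mathsf TF\|_{C^k}\le C_k\|F\|_{(sk)},\qquad \mathsf TF=\Gc(F-\mathsf SF)\ \text{ on }\Sigma_1 .
$$
By \eqref{eq_S}, after increasing $R_0$, the operator $\mathsf S$ has norm at most $1/2$ on ${L^1(N)}^K$. Moreover $\|\mathsf SF\|_{(m)}\le C_m\|F\|_1$. Hence $(1-\mathsf S)^{-1}=1+\mathsf S(1-\mathsf S)^{-1}$ is bounded for every norm $\|\cdot\|_{(m)}$. The operator $E_0=\mathsf T(1-\mathsf S)^{-1}$ therefore satisfies
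$$
E_0F=\Gc F\ \text{ on }\Sigma_1,\qquad\|E_0F\|_{C^k}\le C_k\|F\|_{(sk)},
$$
and $E_0F$ is supported in a fixed compact set.

\subsection{High frequencies}
Take a partition of unity $\sum_{j\ge0}\psi_j=1$ on $[0,\infty)$, with $\psi_0\in C_c^\infty(-1,1)$ and $\psi_j(t)=\psi(4^{-j}t)$ for $j\ge1$, where $\psi\in C_c^\infty(0,1)$. Take functions $\tilde\psi_j$ of the same form, equal to $1$ on the support of $\psi_j$. Let $G_j$ be the dilate of $\tilde\psi_j(L)F$ defined by $\Gc G_j(\xi)=\Gc(\tilde\psi_j(L)F)(2^j\cdot\xi)$, and set
$$
EF(\xi)=\sum_{j\ge0}\psi_j(\xi_1)\,(E_0G_j)(2^{-j}\cdot\xi).
$$
This equals $\Gc F$ on $\Sigma$.

For $j\ge1$ we have $\tilde\psi_j(L)F=4^{-jm}(L^mF)*\kappa$, where $\kappa$ is an $L^1$-normalised contraction of a fixed Schwartz function. Hence $\|G_j\|_{(sk)}\le C_{k,m}2^{j(sk-2m)}\|L^mF\|_{(sk)}$. Also $\|G_0\|_{(sk)}\le C_k\|F\|_{(sk)}$. The $j$-th term of the sum is supported where $1+|\xi|_\Dc\asymp2^j$, and \eqref{eq_main} follows.\qed

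\section{Peaks and slices}
\label{sec_tools}

\subsection{Peaks}
We first attach to a point of the spectrum a point of $\Nc$ near which it is concentrated.

\begin{lem}\label{lem_peak}
For every $\eta\in\Sigma_4$ there are $\ell=(v,\zeta)$ with $|\ell|\le C$, and a smooth function $U$ on $\Vc$ with $U(0)=1$ and $\|d^jU(x)\|\le C_j(1+|x|)^j$, such that
\begin{equation}\label{eq_peak}
\Gc F(\eta)=\int_NF(n)\,e^{i\langle\ell,n\rangle}\,U(|J_\zeta|^{1/2}x)\,dn
\end{equation}
for every $F\in{L^1(N)}^K$, and for $F=\kappa_g$ with $g$ a polynomial.
\end{lem}

We call such a point $\ell$ a \emph{peak} of $\eta$. If $\ell$ is a peak, so is $k\ell$ for $k\in K$.

\begin{proof}
Write $\eta=\xi(V)\in\Sigma(O)$ and $\pi=\pi_O$. Let $u\in V$ be nonzero and let $u_0$ be the vacuum vector. The function $|\langle\pi(n)u_0,u\rangle|$ attains a positive maximum at some $n_1=(x_1,y_1)$. Put
$$
\psi(n)=\langle\pi(n)\pi(n_1)u_0,u\rangle\big/\langle\pi(n_1)u_0,u\rangle .
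$$
Since $\pi(F)^*u=\overline{\Gc F(\eta)}\,u$, we have $\int F\psi=\Gc F(\eta)$. Commuting $\pi(n)$ with $\pi(n_1)$ gives $\psi(n)=e^{i\langle\ell,n\rangle}U(|J|^{1/2}x)$, where $\ell=\ell_O-Jx_1$ and $U(z)=\langle W(z)u_0,u'\rangle$ for some vector $u'$. We extend $U$ from $Z$ to $\Vc$ by orthogonal projection.

We have $|U|\le U(0)=1$, and $e^{|z|^2/4}U(z)$ is entire for one of the complex structures $\pm I$. Cauchy's inequalities on polydiscs of radius $(1+|z|)^{-1}$ give the bounds on $d^jU$. Finally $|\zeta|\le C$ by \eqref{eq_osc}, and \eqref{eq_peak} applied with $g=\xi_1$ gives $|v|^2\le\eta_1+C|v|+C$.
\end{proof}

\begin{lem}\label{lem_small}
Suppose that $\eta\in\Sigma_4$ has a peak within distance $\eps\le1$ of an orbit $O$.
\begin{itemize}
\item[(i)] If $G\in{\Sc(N)}^K$ and $\hat G$ vanishes to order $M$ on $O$, then $|\Gc G(\eta)|\le C_M\eps^{M/2}\|G\|_{(4M)}$.
\item[(ii)] $\min\{1,\dist(\eta,\Sigma(O))\}\le C\eps^c$.
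\end{itemize}
\end{lem}

\begin{proof}
Write $n=n'+n''$ with $n'\in Z$ and $n''\in\Rc\oplus\Wc$. The hypothesis of (i) says that $\int G(n)e^{i\langle\ell_O,n\rangle}(n'')^\beta dn''=0$ for all $n'$ and all $|\beta|<M$. For $a\in\Rc$ we have
$$
\big||J_\zeta|^{1/2}a\big|^2\le|J_{\zeta-\zeta_0}a|\,|a|\le C\eps|a|^2 .
$$
So the $n''$-derivatives of order $M$ of $e^{i\langle\ell-\ell_O,n\rangle}U(|J_\zeta|^{1/2}x)$ are at most $C_M\eps^{M/2}(1+|n|)^M$. Expand this function in $n''$ by Taylor's formula and insert it in \eqref{eq_peak}. Only the remainder contributes. Since $1+|n|\le C(1+|n|_N)^2$, this proves (i).

Let $\delta$ be the left-hand side of (ii), and assume $\delta>0$. Take a bump function $f$ of radius $\delta$ with $f(\eta)=1$ and $f=0$ on $\Sigma(O)$. Then $\hat\kappa_f=0$ on $O$. Part (i) and Lemma~\ref{lem_hula} give $1\le C\eps^{1/2}\delta^{-C}$.
\end{proof}

\subsection{Slices}
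Fix an orbit $O$, and let $\kk$ be the Lie algebra of $K$. Put
$$
Y_1=\Rc\ominus\kk_{\zeta_0}\omega,\qquad Y_2=\Wc\ominus\kk\zeta_0,\qquad Y=Y_1\oplus Y_2 .
$$
Let $\ell=\ell_O+|J|^{1/2}z\in O$ and $e\in\Nc$. Subtracting from $e$ a vector $A_1\ell$ with $A_1\in\kk$ brings its $\Wc$-component into $Y_2$. Subtracting then $A_2\ell$ with $A_2\in\kk_{\zeta_0}$ brings its $\Rc$-component into $Y_1$. Thus
\begin{equation}\label{eq_decomp}
e=A(z)\ell+e'(z),\qquad A(z)\in\kk,\quad e'(z)\in Z\oplus Y,
\end{equation}
where $A$ and $e'$ are polynomials of degree at most $2$. By a dimension count, $Z\oplus Y$ is a complement of $\kk\ell_O$.

For a function $f$ on $\Nc$ we set
$$
f_O(z,a,b)=f(\omega+|J|^{1/2}z+a,\ \zeta_0+b),\qquad(z,a,b)\in Z\times\Rc\times Y_2 .
$$
We give the variables $z,a,b$ the \emph{weights} $0,1,3$. Functions on $Z\oplus Y$ are extended to $a\in\Rc$ by orthogonal projection onto $Y_1$.

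The action of $K$ on $\Nc$ has finitely many orbit types \cite{Bre}. So the quadruples $(K_O,Z,Y_1,Y_2)$, with $Z$ a unitary and $Y_i$ an orthogonal representation, fall into finitely many isomorphism classes. Constants that depend only on the class are therefore uniform in $O$. For each class we fix non-constant generators $\sigma_i$ of ${\Pc(Z\oplus Y)}^{K_O}$, homogeneous in each of $z,a,b$. Let $w_i$ be their weights, and let $m_0$ bound their degrees for all classes.

We shall use the equivariant polynomial map
\begin{equation}\label{eq_tau}
\tau(v,\zeta)=(\Pi(\zeta)v,\zeta),\qquad\Pi(\zeta)=\prod_\lambda(1+\lambda^{-2}J_\zeta^2),
\end{equation}
where $\lambda$ runs over the positive eigenvalues of $|J|$. The operator $\Pi(\zeta_0)$ is the orthogonal projection onto $\Rc$, so $\tau=\ell_O$ on $O$.

\begin{lem}\label{lem_lift}
There is $m_1$, independent of $O$, with the following property. Let $\sigma\in{\Pc(Z\oplus Y)}^{K_O}$ have degree at most $m_0$ and be homogeneous in each of $z,a,b$. Then there is $P\in{\Pc(\Nc)}^K$, of degree at most $m_1$, such that $P_O-\sigma$ has only terms of weight greater than that of $\sigma$.
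\end{lem}

\begin{proof}
Let $X,X'$ be $K$-modules, $x_0\in X$, and let $S$ be a $K_{x_0}$-invariant complement of $\kk x_0$. By the slice theorem \cite{Bre}, a smooth $K_{x_0}$-equivariant map $x_0+S\to X'$ extends equivariantly near $Kx_0$. The $1$-jet of the extension at $x_0$ is that of an equivariant polynomial map, by Weierstrass approximation, averaging, and the finite dimension of the space of jets. The degree of this map can be bounded in terms of $X,X'$ alone. Indeed, equivariant polynomial maps form a finitely generated module over ${\Pc(X)}^K$, and each invariant has the same $1$-jet at $x_0$ as an affine combination of fixed generators.

We thus obtain equivariant polynomial maps of bounded degree as follows:
\begin{itemize}
\item $\Gamma:\Wc\to\End\Vc$, with $\Gamma(\zeta_0)=|J|^{-1/2}$ on $Z$ and $\Gamma(\zeta_0)=0$ on $\Rc$;
\item $\alpha:\Nc\to\Vc$, with $\alpha(\ell_O+a)=\mathrm{pr}_{Y_1}a+O(|a|^2)$ for $a\in\Rc$; here we extend $\ell_O+z+a+b\mapsto a$ from $\ell_O+Z\oplus Y$, and use that the extension vanishes on $K\ell_O$;
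\item $\beta:\Wc\to\Wc$, with $\beta(\zeta_0+b)=b+O(|b|^2)$ for $b\in Y_2$;
\item $\tilde\sigma$, from $\Nc$ to the polynomials on $\Vc\times\Vc\times\Wc$ with the same three degrees as $\sigma$, such that $\tilde\sigma(\ell_O)$ is $\sigma$ composed with the projections onto $Z,Y_1,Y_2$.
\end{itemize}
Define the invariant polynomial
$$
P(\ell)=\tilde\sigma(\tau\ell)\big(\Gamma(\zeta)v,\ \alpha(\tau\ell),\ \beta(\zeta)\big).
$$
In the coordinates $(z,a,b)$, we have $\tau\ell=\ell_O+a$ modulo weight $\ge3$. Hence $\tilde\sigma(\tau\ell)$ and its three arguments equal $\sigma$, $z$, $\mathrm{pr}_{Y_1}a$ and $b$, up to terms of higher weight.
\end{proof}

Let $\Lambda(O)$ be the least number $\Lambda\ge2$ such that the positive eigenvalues of $|J|$ are at least $1/\Lambda$, and such that one can take $\|P\|\le\Lambda\|\sigma\|$ in Lemma~\ref{lem_lift} for all $\sigma$. It is finite. The degrees involved are bounded and compact linear groups are algebraic. By the Tarski--Seidenberg theorem, $\Lambda$ is therefore a semialgebraic function of $\ell\in\Nc$, through the orbit containing $\ell$. It is not locally bounded in general. The next lemma, proved in the appendix, compensates for this.

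\begin{lem}\label{lem_cover}
Let $X$ be a compact semialgebraic set, $\Lambda:X\to[2,\infty)$ a semialgebraic function, and $A\ge1$. There is an integer $B$ such that, for all $\ell\in X$ and $R\ge2$, there are $\ell'\in X$ and $T\in[R,R^B]$ with $\Lambda(\ell')\le T$ and $|\ell-\ell'|\le T^{-A}$.
\end{lem}

Let $H$ be the identity component of $K_O$.

\begin{lem}\label{lem_mf}
For small $t=(a,b)\in Y$, the identity component of the stabiliser of $t$ in $K_O$ acts on the Fock space of $Z$ without multiplicities. In particular, so does $H$.
\end{lem}

\begin{proof}
The group $K'=K_{\zeta_0}\cap K_b$ is the stabiliser of $\zeta_0+rb$ for all small $r>0$. Two $K'$-invariant Schwartz functions on $\Vc\times\{\zeta_0+rb\}$ extend to elements of ${\Sc(\Nc)}^K$, so they commute for $\star$. Letting $r\to0$, we see that ${\Sc(\Vc)}^{K'}$ is commutative for the product associated with $J$. This product restricts to the Weyl product on $\omega+a+Z$.

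The stabiliser $K''$ of $\omega+a$ in $K'$ is the stabiliser of $t$ in $K_O$. Every $K''$-invariant Schwartz function on $\omega+a+Z$ extends to an element of ${\Sc(\Vc)}^{K'}$. Hence the $K''$-invariant operators with Schwartz symbols commute, and $K''$ acts without multiplicities.

Its identity component then has bounded multiplicities. They cannot exceed one. Indeed, two independent highest weight polynomials $h_1,h_2$ of equal weight would give the $j+1$ independent ones $h_1^ih_2^{j-i}$, for every $j$.
\end{proof}

\section{Proof of Theorem~\ref{thm_main}}
\label{sec_proof}

Until the last paragraph of this section, we fix an orbit $O$, a point $\xi^0=\xi(V)\in\Sigma(O)\cap\Sigma_3$, and a number $T\ge\Lambda(O)$. By \eqref{eq_osc}, $|\ell_O|\le C$. As $T\ge2$, a constant $C$ can be absorbed in a power $T^C$. It is essential that the exponents written $C$ or $c$ below do not depend on the order of approximation.

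\subsection{Interpolation on the slice}
The first lemma represents operators by polynomial symbols. It is proved in the appendix.

\begin{lem}\label{lem_interp}
Let $\xi(V')\in\Sigma(O)\cap\Sigma_4$ and $m\ge1$. Let $\Ec$ be spanned by the vectors $\Op(h)u$, with $u\in V+V'$ and $h$ a polynomial of degree at most $m$. Let $A\in\End\Ec$ preserve every irreducible $H$-subspace. Assume that, under conjugation by $H$, it has only components whose highest weights have norm at most $m$.

Then $A=\Op(p)$ on $\Ec$ for a polynomial $p$, linear in $A$, with $\deg p\le Cm$ and $\|p\|\le C_mT^{Cm}\|A\|$.
\end{lem}

The second lemma passes from symbols on the slice to polynomials in $\Dc$.

\begin{lem}\label{lem_star}
Let $m\ge1$. Let $p\in{\Pc(Z\oplus Y)}^{K_O}$ have degree at most $m$ and only terms of weight at least $M$. Then there is a polynomial $g$ on $\Rb^q$, linear in $p$, such that:
\begin{itemize}
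\item[(i)] $\deg g\le Cm$ and $\|g\|\le C_mT^{Cm}\|p\|$;
\item[(ii)] $g$ vanishes to order $cM$ at $\xi^0$;
\item[(iii)] on $Z\oplus Y$, the polynomial $(\hat\kappa_g)_O-p$ has only terms of weight $>m$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\tilde P(z,a,b)=P_O(z,a/T,b/T^3)$. Let $P_i$ be $T^{w_i}$ times a lift of $\sigma_i$ of norm at most $CT$, given by Lemma~\ref{lem_lift}. Then $\tilde P_i$ is $\sigma_i$ plus terms of higher weight, and $\|\tilde P_i\|\le C$.

In the rescaled variables, the operator $\langle J_\zeta\partial_v,\partial_{v'}\rangle$ of \eqref{eq_star} becomes
$$
\langle I\partial_z,\partial_{z'}\rangle+T^{-3}\big\langle J_b(|J|^{-1/2}\partial_z+T\partial_a),\ |J|^{-1/2}\partial_{z'}+T\partial_{a'}\big\rangle .
$$
The second term has bounded coefficients and raises the weight. Neither term raises the degree. For a multi-index $\gamma$, let $P^{\star\gamma}$ be the $\star$-monomial in the $P_i$. Let $\sigma^{\#\gamma}$ be the corresponding ordered monomial in the $\sigma_i$ for the Weyl product in $z$. It follows that $\widetilde{P^{\star\gamma}}$ is $\sigma^{\#\gamma}$ plus terms of higher weight, with coefficients bounded by $C_\gamma$.

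Define the \emph{size} of a monomial as its degree minus $m_1$ times its weight. The terms of $\tilde P_i-\sigma_i$ have size at most $-m_1w_i$, which is at most the size of $\sigma_i$. So no term of $\widetilde{P^{\star\gamma}}$ has larger size than $\sigma^\gamma$. Also, $\sigma^{\#\gamma}-\sigma^\gamma$ is invariant, with the same weight as $\sigma^\gamma$ and lower degree. Hence every invariant of weight $w$ and degree at most $d$ is a linear combination of the $\sigma^{\#\gamma}$ of weight $w$ and degree at most $d$. We fix such a linear representation for each class.

Start from $p(z,a/T,b/T^3)$, whose terms have size at most $m$. Remove its terms of weight $M,M+1,\dots,m$ in turn, by subtracting multiples of the $\widetilde{P^{\star\gamma}}$ restricted to $Z\oplus Y$. Sizes remain at most $m$ throughout. We obtain a sum $\sum c_\gamma P^{\star\gamma}$ in which each $\sigma^\gamma$ has weight in $[M,m]$ and degree at most $(1+m_1)m$, and $|c_\gamma|\le C_m\|p\|$. The polynomial
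$$
g=\sum_\gamma c_\gamma\prod_i(P_i^\natural)^{\gamma_i}
$$
satisfies (iii). It satisfies (i) because $\|P_i^\natural\|\le T^C$. If $w_i>0$, then $P_i=0$ on $O$, so $P_i^\natural(\xi^0)=0$. Each product contains at least $M/(3m_0)$ such factors, which gives (ii).
\end{proof}

\begin{lem}\label{lem_sep}
\begin{itemize}
\item[(i)] If $V'\ne V$, then $|\xi(V')-\xi^0|\ge T^{-C}$.
\item[(ii)] If $\eta\in\Sigma$ and $|\eta-\xi^0|\le\eps\le1$, then $\eta$ has a peak within $T^C\eps^c$ of $O$.
\end{itemize}
\end{lem}

\begin{proof}
For (i) we may assume $\xi(V')\in\Sigma_4$. Apply Lemma~\ref{lem_interp} with $m=1$ to the orthogonal projection onto $V$, and average the resulting symbol over $K_O$. Lemma~\ref{lem_star} then gives a polynomial $g$ of bounded degree with $\|g\|\le T^C$, $g(\xi^0)=1$ and $g(\xi(V'))=0$. This proves (i).

For (ii), let $\rho$ be the map whose components are generators of ${\Pc(\Nc)}^K$. It separates the $K$-orbits. By \L ojasiewicz's inequality \cite[Section~2.6]{BCR}, on bounded sets,
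\begin{equation}\label{eq_loj}
\dist(K\ell,K\ell')\le C|\rho(\ell)-\rho(\ell')|^c .
\end{equation}
Let $\ell=(v,\zeta)$ be a peak of $\eta$. For an invariant polynomial $P$, \eqref{eq_peak} reads
\begin{equation}\label{eq_natural}
P^\natural(\eta)=\big[P(v-i|J_\zeta|^{1/2}\partial,\ \zeta)\,U\big](0).
\end{equation}
Taking $P(v,\zeta)=\rho(0,\zeta)$ gives $|\rho(0,\zeta)-\rho(0,\zeta_0)|\le C\eps$. So, after moving $\ell$ by $K$, we have $|\zeta-\zeta_0|\le C\eps^c$. The map $\zeta\mapsto|J_\zeta|^{1/2}$ is H\"older continuous and $\Pi(\zeta_0)|J|^{1/2}=0$. Hence $\|\Pi(\zeta)|J_\zeta|^{1/2}\|\le T^C\eps^c$.

Now take $P=\rho\circ\tau$, with $\tau$ as in \eqref{eq_tau}. It has norm at most $T^C$ and equals $\rho(\ell_O)$ on $O$, so $P^\natural(\xi^0)=\rho(\ell_O)$. By \eqref{eq_natural}, $|\rho(\tau\ell)-\rho(\ell_O)|\le T^C\eps^c$. We may assume that this bound is at most $1$, since otherwise (ii) is trivial. Then $\tau\ell$ is bounded. By \eqref{eq_loj}, after moving $\ell$ by $K$ again, $|\tau\ell-\ell_O|\le T^C\eps^c$. This remains true, with a larger $C$, when $\Pi(\zeta)$ is replaced by $\Pi(\zeta_0)$. Finally, $|(\Pi(\zeta_0)v,\zeta)-\ell_O|=\dist(\ell,O)$.
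\end{proof}

By (i), we can fix a bump function $\chi$ of radius $T^{-C}$, equal to $1$ on a smaller ball of radius $T^{-C'}$ about $\xi^0$, such that $\pi_O(\kappa_\chi)$ is the orthogonal projection onto $V$.

\subsection{A Geller-type lemma}
The next result doubles the order of vanishing on $O$.

\begin{prop}\label{prop_geller}
Let $M\ge0$ and $M'=2M+1$. Let $F\in{L^1(N)}^K$ have finite moments of all orders, and suppose that $\hat F$ vanishes to order $M$ on $O$. Then there is a polynomial $g$, linear in $F$ and vanishing to order $cM$ at $\xi^0$, with
$$
\deg g\le CM',\qquad\|g\|\le C_MT^{CM'}\|F\|_{(4M')},
$$
such that the Fourier transform of $(F-\kappa_g)*\kappa_{\chi^{2M'}}$ vanishes to order $M'$ on $O$.
\end{prop}

\begin{proof}
\emph{Construction of $g$.} For $t\in Y$ let
$$
A(t)=\Op\big(\hat F_O(\cdot,t)\big)=\int_NF(n)e^{i\langle t,n\rangle}\pi_O(n)\,dn .
$$
This map is $K_O$-equivariant. By Lemma~\ref{lem_mf}, $A(t)$ preserves each irreducible $H$-subspace when $t$ is small. So do its Taylor coefficients $A_\beta$ at $0$. For $|\beta|<2M'$, these have norm at most $C_M\|F\|_{(4M')}$, and they vanish if $|\beta|<M$. The $A_\beta$ with $|\beta|=j$ span a quotient of the $j$-th symmetric power of $Y$, so only highest weights of norm at most $Cj$ occur.

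Apply Lemma~\ref{lem_interp} with $V'=V$ and $m=CM'\ge10M'$. It gives symbols $p_\beta$ with $\Op(p_\beta)=A_\beta$ on $\Ec$. Let $p$ be the $K_O$-average of $\sum_{M\le|\beta|<2M'}p_\beta(z)t^\beta$. Its coefficients still represent the $A_\beta$ on $\Ec$. Let $g$ be given by Lemma~\ref{lem_star}, with a parameter $CM'\ge6M'$ that bounds $\deg p$. Then $g$ has the stated degree, norm and order of vanishing. With $G=F-\kappa_g$ and $f=\hat G$, we have
\begin{equation}\label{eq_slicejets}
\Op\big(\partial_t^\beta f_O(\cdot,0)\big)=0\ \text{ on }\Ec,\qquad|\beta|<2M' .
\end{equation}

\emph{Derivatives in all directions.} Since $f$ is $K$-invariant, for $A\in\kk$ we have
$$
d^jf(\ell)(A\ell,e_2,\dots,e_j)=-\sum_{i\ge2}d^{j-1}f(\ell)(e_2,\dots,Ae_i,\dots,e_j).
$$
Take a derivative of order $j$ at $\ell\in O$, with an argument outside $Z\oplus Y$. Apply \eqref{eq_decomp} to that argument, and then the identity above. This lowers the sum of the order and the number of such arguments, at the price of coefficients of degree at most $2$ in $z$. The process stops after at most $2j$ steps. Hence every derivative of $f$ of order $j$, restricted to $O$, is a linear combination of functions
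$$
z^\gamma\partial_z^{\gamma'}\partial_t^\beta f_O(z,0),\qquad|\gamma|\le4j,\quad|\gamma'|+|\beta|\le j .
$$
Multiplying or differentiating a symbol in $z$ amounts to taking an anticommutator or a commutator with the quantisation of a linear function. Since $5j\le10M'$ for $j<2M'$, \eqref{eq_op} and \eqref{eq_slicejets} give
\begin{equation}\label{eq_killV}
\pi_O(hG)V=0\quad\text{for all polynomials $h$ on $N$ of degree }<2M' .
\end{equation}

\emph{Localisation.} Let $G_j=G*\kappa_{\chi^j}$, with $G_0=G$. If $h(nn')=\sum h'(n)h''(n')$, then
$$
\pi_O\big(h\,(G'*G'')\big)=\sum\pi_O(h'G')\,\pi_O(h''G'').
$$
By commutativity, $G_j=\kappa_{\chi^j}*G$. So \eqref{eq_killV} also holds for each $G_j$.

We claim that, for $j\le2M'$, we have $\pi_O(hG_j)=0$ whenever $h$ has degree $<j$ with respect to the dilations. This is empty for $j=0$. Assume it for some $j<2M'$, and let $h$ be homogeneous of degree at most $j$. Expand $\pi_O(hG_{j+1})$ using $G_{j+1}=G_j*\kappa_\chi$. The terms in which $h'$ has lower degree than $h$ vanish by induction. The remaining term is $\pi_O(hG_j)\pi_O(\kappa_\chi)$, which vanishes because $\pi_O(\kappa_\chi)$ has range $V$. This proves the claim.

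For $j=2M'$, the claim covers all polynomials of ordinary degree $<M'$. By \eqref{eq_op}, $\hat G_{2M'}$ vanishes to order $M'$ on $O$.
\end{proof}

\subsection{End of the proof}
Let $F\in{L^1(N)}^K$ be supported in $B_T$, with $\|F\|_1=1$. Put $M_j=2^j-1$ and $F_0=F$. Proposition~\ref{prop_geller} produces, successively and linearly in $F$, polynomials $g_j$ and functions
$$
F_{j+1}=(F_j-\kappa_{g_j})*\kappa_{\chi^{2M_{j+1}}},
$$
such that $\hat F_j$ vanishes to order $M_j$ on $O$.

For $j\ge1$, we have $F_j=F*\kappa_{\chi^e}-\sum_{i<j}\kappa_{g_i\chi^{e_i}}$, with positive integers $e,e_i$ depending only on $j$ and $i$. Set $a_j=1+\sum_{i<j}\|g_i\|$. Lemma~\ref{lem_hula} gives
$$
\|F_j\|_{(m)}\le C_{j,m}T^{C(m+1)}a_j ,
$$
and this is also true for $j=0$. Hence $a_{j+1}\le C_jT^{C2^j}a_j$. Summing the geometric series of exponents gives $a_j\le C_jT^{C2^j}$.

Let $|\xi-\xi^0|\le\eps$, with $\eps$ so small that $\chi=1$ on the real ball of this radius. For $j\ge1$ and complex $\xi$, the vanishing of $g_j$ at $\xi^0$ gives
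$$
|g_j(\xi)|\le C_j(T^C\eps^c)^{M_j}.
$$
Moreover $g_0(\xi^0)=\Gc F(\xi^0)$, so $|g_0(\xi)|\le1+T^C\eps$. For $\xi\in\Sigma$ and $j\ge1$, Lemmas~\ref{lem_sep}(ii) and~\ref{lem_small}(i) give
$$
\Big|\Gc F(\xi)-\sum_{i<j}g_i(\xi)\Big|=|\Gc F_j(\xi)|\le C_j(T^C\eps^c)^{M_j},
$$
provided that $T^C\eps^c\le1$.

Choose $\eps=T^{-A}$, where $A$ is a large integer depending only on the pair and on $\Dc$. On the complex ball of radius $T^{-A}$ about $\xi^0$, the polynomial $g=\sum_{i<j}g_i$ then satisfies
\begin{equation}\label{eq_local}
|g|\le2+C_jT^{-1},\qquad\text{and}\qquad|g-\Gc F|\le C_jT^{-M_j}\ \text{ on }\Sigma .
\end{equation}

We can now verify (H$_s$). Let $X$ be a closed ball containing all peaks of points of $\Sigma_2$. Apply Lemma~\ref{lem_cover} with a large exponent $A'$, and let $B$ be the resulting integer. Given $\eta\in\Sigma_2$ and $R\ge2$, we find an orbit $O$ and $T\in[R,R^B]$ such that $\Lambda(O)\le T$ and a peak of $\eta$ lies within $T^{-A'}$ of $O$. If $A'$ is large enough, Lemma~\ref{lem_small}(ii) gives $\xi^0\in\Sigma(O)$ with $|\eta-\xi^0|\le T^{-A}/2$; in particular $\xi^0\in\Sigma_3$. So \eqref{eq_local} holds on the ball of radius $R^{-AB}/2$ about $\eta$. Finally, let $j=j(R)$ tend to infinity so slowly that $C_j\le R$ for $R\ge R_0$. Then $|g|\le3$ and the error is at most $R^{1-M_{j(R)}}$. This is (H$_s$) with $s=AB$, and Proposition~\ref{prop_global} concludes the proof.\qed

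\section{Proof of Theorem~\ref{thm_sharp}}
\label{sec_N32}

In this section $N=N_{3,2}$. For $\eta\in\Sigma$, put $T=\eta_1^{1/2}$ and let $\Omega_\eta\subset\Cb^3$ be the polydisc
$$
|\xi_1-\eta_1|<c_0(1+T)^{-2},\qquad|\xi_2-\eta_2|<c_0,\qquad|\xi_3-\eta_3|<c_0(1+T)^{-1}.
$$

\begin{prop}\label{prop_N32}
There are $c_0,C$ such that, for every $\eta\in\Sigma$, some continuous function $\Phi$ on $\Omega_\eta\times B_1$ is holomorphic in $\xi$, bounded by $C$, and equal to $\phi_\xi(n)$ for $\xi\in\Sigma\cap\Omega_\eta$.
\end{prop}

This implies (H$_4$), with no error term. Indeed, for $\eta\in\Sigma_2$ and $R\ge1$, dilation by $R$ maps the ball of radius $cR^{-4}$ about $\eta$ into $\Omega_{R\cdot\eta}$, and we take $g(\xi)=\int F(n)\Phi(R\cdot\xi,R^{-1}\cdot n)\,dn$. The first part of Theorem~\ref{thm_sharp} then follows from Proposition~\ref{prop_global}.

We now prove Proposition~\ref{prop_N32}, with $n\in B_1$ throughout. On the sheet of index $l$ of $\Sigma$, the function
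$$
\nu(\xi)=\xi_1\xi_2^{-1/2}-\xi_3^2\xi_2^{-3/2}
$$
equals $2l+1$. Put $\lambda_0=\eta_2^{1/2}$, so that $|\eta_3|\le T\lambda_0$. The argument depends on whether $\lambda_0$ is smaller or larger than $\gamma T^{2/3}$, for a small constant $\gamma$ fixed below.

\subsection{An entire extension}
For the Heisenberg group, such an extension appears in \cite{ADR3}. Let $u_{\mu,\lambda}(t)$ be the even entire solution of
$$
-u''-t^{-1}u'+\tfrac14\lambda^2t^2u=\mu u,\qquad u(0)=1 .
$$
Its Taylor coefficients are polynomials in $\mu,\lambda$, and it equals $\Lc_l(\lambda t^2/2)$ when $\mu=\lambda(2l+1)$. Its power series is majorised by that of the solution of $u''+t^{-1}u'=(|\mu|+|\lambda|^2t^2/4)u$. Hence $|u_{\mu,\lambda}(t)|\le e^{C(|\mu|^{1/2}+|\lambda|)}$ on any fixed disc.

Replace the Laguerre function in \eqref{eq_sph} by $u_{\mu,\lambda}(|x\wedge\theta|)$. We obtain an entire function of $(\mu,\lambda,r,n)$, bounded by $e^{C(|\mu|^{1/2}+|\lambda|+|r|)}$ for $n$ in a fixed complex polydisc. Its Taylor coefficients in $n$ are polynomials in $(\mu,\lambda,r)$.

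On the other hand, the Taylor coefficients of $\phi_\xi$ at $0$ are polynomials $c_\beta(\xi)$, since the $K$-average of a derivative at $0$ comes from a polynomial in $\Dc$. The two families of coefficients agree at $\xi=(\mu+r^2,\lambda^2,\lambda r)$ whenever $\lambda>0$ and $\mu/\lambda$ is an odd positive integer. Therefore they agree identically.

If $|\xi_1|,|\xi_3|\le t^2$ and $|\xi_2|=t^2$, then $|\lambda|=t$, $|r|\le t$ and $|\mu|\le2t^2$. Cauchy's inequalities in $n$ and the maximum principle in $\xi_2$ now show that $\Phi^0(\xi,n)=\sum c_\beta(\xi)n^\beta$ is entire in $\xi$, with
\begin{equation}\label{eq_entire}
|\Phi^0(\xi,n)|\le Ce^{C|\xi|^{1/2}} .
\end{equation}
It equals $\phi_\xi(n)$ on $\Sigma$. This settles the proposition for bounded $T$. From now on $T$ is large.

\subsection{Dense sheets: $\lambda_0\le\gamma T^{2/3}$}
We show that $\Phi^0$ is itself bounded on $\Omega_\eta$. Put
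$$
h(\tau,a,b)=\Phi^0\big((\tau^2,\ a^2+b^2,\ \tau a),\,n\big),\qquad a_0=\eta_3/T,\quad b_0=(\eta_2-a_0^2)^{1/2}.
$$
Both $a_0$ and $b_0$ are real, of modulus at most $\lambda_0$. By \eqref{eq_entire}, $|h|\le e^{C_1T}$ when $|\tau|,|a|,|b|\le2T$. Let $\eps$ be small and $\gamma=\eps^{4/3}$. Fix real $\tau,a$ with $|\tau-T|\le1$ and $|a-a_0|\le1$, so that $|a|\le2\gamma T^{2/3}$.

Call a real number $b$ a \emph{node} if $\nu=\tau^2b^2(a^2+b^2)^{-3/2}$ is an odd positive integer. A node gives a point of $\Sigma$, so $|h|\le1$ there.

We claim that every subinterval of $[-\eps T,\eps T]$ of length $C_2\eps^2$ contains a node, where $C_2\ge10$ is an absolute constant. We have
$$
\partial_b\nu=\tau^2b(2a^2-b^2)(a^2+b^2)^{-5/2}.
$$
Let $\delta$ be the distance from $b$ to $\{0,\pm\sqrt2a\}$. Then $(a^2+b^2)^{1/2}\le\delta+3|a|$, and two of these three points are at distance at least $c(\delta+|a|)$ from $b$. On one tenth of the subinterval we have $\eps^2\le\delta\le\eps T$. There,
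$$
|\partial_b\nu|\ge\frac{cT^2\delta}{\delta^3+|a|^3}\ge c\min\{\eps^{-2},\ \eps^2\gamma^{-3}\}=c\eps^{-2}.
$$
So $\nu$ varies by at least $2$ if $C_2$ is large, and the claim follows.

We use the two-constants theorem in the following form. Let $f$ be holomorphic on a closed disc with real centre $z_0$ and radius $r$. If $|f|\le me^A$ on the disc, with $A\ge0$, and $|f|\le m$ on its real diameter, then
\begin{equation}\label{eq_two}
|f(z)|\le m\exp\big(CA|z-z_0|/r\big).
\end{equation}

Set
$$
f(b)=h(\tau,a,b)\exp\big(-16C_1(b-b_0)^2/(\eps^2T)\big).
$$
Let $m$ be the maximum of $1$ and of $|f|$ on the real interval $|b-b_0|\le\eps T/2$. On the complex disc with this diameter, $|f|\le e^{5C_1T}$. On the part of the interval where $|b-b_0|\ge\eps T/4$, we have $|f|\le1$.

For real $b$ with $|b-b_0|\le\eps T/3$, apply \eqref{eq_two} on the disc of radius $\eps T/6$ about $b$. It gives $|f(z)|\le me^{C|z-b|/\eps}$, hence $|f'(b)|\le Cm/\eps$, with $C$ independent of $\eps$. If $m>1$, the maximum is attained within $\eps T/4$ of $b_0$, and within $C_2\eps^2$ of a node. Thus
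$$
m\le1+CC_2\eps m .
$$
We fix $\eps$, and with it $\gamma$, so that this forces $m\le2$.

It follows that $|h(\tau,a,b)|\le C$ for complex $b$ with $|b-b_0|\le1$. Now apply \eqref{eq_two} with $r=1$, first in $\tau$ and then in $a$. The bound extends to complex $\tau,a$ with $|\tau-T|\le1/T$ and $|a-a_0|\le1/T$.

Finally, let $\xi\in\Omega_\eta$, and put $\tau=\xi_1^{1/2}$ and $a=\xi_3/\tau$. Then $|\tau-T|$ and $|a-a_0|$ are $O(T^{-2})$. Hence $|\xi_2-a^2-b_0^2|\le1$ if $c_0\le1/2$, and one square root $b$ of $\xi_2-a^2$ satisfies $|b-b_0|\le1$. So $|\Phi^0(\xi,n)|\le C$.

\subsection{Separated sheets: $\lambda_0>\gamma T^{2/3}$}
On $\Omega_\eta$, the derivatives of $\nu$ in $\xi_1,\xi_2,\xi_3$ are respectively $O(1/\lambda_0)$, $O(T^2/\lambda_0^3)$ and $O(T/\lambda_0^2)$. So $\nu$ varies by at most $Cc_0\gamma^{-3}$, which is less than $2$ for small $c_0$. Hence $\Omega_\eta$ meets only one sheet, whose index satisfies $l\le T^2/\lambda_0$.

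Define $\Phi$ by \eqref{eq_sph} with this $l$, and with $\lambda=\xi_2^{1/2}$ and $r=\xi_3/\lambda$. The imaginary parts of $\lambda$ and $r$ are bounded on $\Omega_\eta$. It remains to bound $\Lc_l(t^2/2)$ for $t=\lambda^{1/2}|x\wedge\theta|$. Here $t'=\operatorname{Im}t$ is $O(\lambda_0^{-3/2})$. If $h_l$ is the normalised Hermite function, then $\Lc_l(t^2/2)=\int e^{itu}h_l(u)^2du$. Therefore
$$
|\Lc_l(t^2/2)|\le\Lc_l(-t'^2/2)\le\exp\big(t'^2/4+\sqrt{2l}\,|t'|\big)\le C,
$$
because $lt'^2\le CT^2/\lambda_0^4\le C$. This proves Proposition~\ref{prop_N32}.

\subsection{Sharpness}
Let $\mathcal X$ be the Fr\'echet space of smooth invariant functions whose left-invariant derivatives all have finite norm $\|\cdot\|_{(a)}$. The points $(1,t_j,0)$ with $t_j=(2j+1)^{-2}$ belong to $\Sigma$. Let $\delta_l(F)$ be the $k$-th divided difference of $t\mapsto\Gc F(1,t,0)$ at $t_l,\dots,t_{l+k}$.

Suppose that $\Gc F$ has a $C^k$ extension for every $F\in\mathcal X$. Then the functionals $\delta_l$ are pointwise bounded on $\mathcal X$, hence equicontinuous.

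Take $F_0\in{\Sc(N)}^K$ with $\Gc F_0=1$ near $(1,0,0)$. Let $F_r$ be its convolution with the normalised measure on the sphere of radius $r\ge1$ in the centre. Each seminorm of $F_r$ is $O(r^{a/2})$. By \eqref{eq_sph}, $\Gc F_r(1,t_j,0)=\sin(r\sqrt{t_j})/(r\sqrt{t_j})$ for large $j$. Hence
$$
\lim_{l\to\infty}|\delta_l(F_r)|=\frac{r^{2k}}{(2k+1)!}.
$$
Equicontinuity forces $2k\le a/2$, contrary to $a<4k$.\qed

\appendix
\section{ }

\subsection{Proof of Lemma~\ref{lem_hula}}
We follow Dixmier's method, as in \cite{Hul}. Let $h_1$ be the heat kernel of $L$ at time $1$, and $h_j=D_jh_1$ for $j\ge2$. By the Gaussian bounds for the heat kernel and its derivatives \cite[Chapter~IV]{VSC}, these functions are integrable against $e^{|n|_N}$. Their Gelfand transforms are the components of $\Theta(\xi)=e^{-\xi_1}(1,\xi_2,\dots,\xi_q)$, a diffeomorphism of $\Rb^q$ onto a half-space.

For $t\in\Rb^q$, let $k_t=h_1*\exp_*(i\sum t_jh_j)$. Then $\|k_t\|_2\le\|h_1\|_2$ and $\int|k_t|e^{|n|_N}\le Ce^{C|t|}$. Splitting the integral at $|n|_N=C'(1+|t|)$ gives $\|k_t\|_{(m)}\le C_m(1+|t|)^{m+Q/2}$. Write $(e^{\xi_1}f)\circ\Theta^{-1}$ as the Fourier integral of a function $\varphi(t)$. Then $\kappa_f=\int\varphi(t)k_t\,dt$, and the lemma follows with any $m_*>q+Q/2$.\qed

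\subsection{Proof of Lemma~\ref{lem_cover}}
We argue by induction on $\dim X$. The function $\Lambda$ is continuous outside a closed semialgebraic set $X'\subset X$ of smaller dimension. If $X'$ is empty, $\Lambda$ is bounded and we take $\ell'=\ell$. Otherwise \L ojasiewicz's inequality \cite[Proposition~2.6.4]{BCR} gives $\Lambda\le C\dist(\cdot,X')^{-C}$ outside $X'$.

Let $B'$ be the integer corresponding to $X'$ and $A+1$. If $\dist(\ell,X')\ge R^{-B'(A+1)}$, take $\ell'=\ell$ and $T=R^B$, with $B\ge B'$ large. If not, apply the induction hypothesis to a point of $X'$ nearest to $\ell$. The resulting $\ell'$ and $T\le R^{B'}$ satisfy $|\ell-\ell'|\le2T^{-A-1}\le T^{-A}$.\qed

\subsection{Proof of Lemma~\ref{lem_interp}}
By Lemma~\ref{lem_mf}, $\Ec$ is a sum $\bigoplus_{\nu\in\Xi}V_\nu$ of inequivalent irreducible $H$-modules, indexed by their highest weights. By \eqref{eq_osc}, $V$ and $V'$ consist of polynomials of degree at most $2T$. Each of them splits into at most $[K_O:H]$ irreducible $H$-modules. Since $\Ec$ is a quotient of $\Pc_{\le m}(Z)\otimes(V+V')$, the set $\Xi$ lies in at most $C$ balls of radius $Cm$, with centres of norm at most $CT$.

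Let $\mathcal A\subset\bigoplus\End V_\nu$ be the sum of the isotypic components with highest weights of norm at most $m$. The trace form is non-degenerate on $\mathcal A$. Let $\mathcal U_j$ be the space of elements of degree at most $j$ in the enveloping algebra of $H$, with an invariant Hilbert norm. The Lie algebra of $H$ acts on the Fock space by operators with symbols of degree at most $2$. So it suffices to represent $A\in\mathcal A$ by an element of $\mathcal U_{Cm}$ of norm at most $C_mT^{Cm}\|A\|$; the element of least norm is linear in $A$.

By duality and projection onto isotypic components, this reduces to the inequality
\begin{equation}\label{eq_dual}
\|B\|\le C_mT^{Cm}\sup\big\{|\tr_\Ec(Bu)|:u\in\mathcal U_{Cm},\ \|u\|\le1\big\},\qquad B\in\mathcal A .
\end{equation}
Put $f_B(h)=\tr_\Ec(Bh)$ for $h\in H$. The supremum in \eqref{eq_dual} controls the derivatives of $f_B$ of order at most $Cm$ at the identity. By Schur orthogonality and Weyl's dimension formula, $\|B\|\le C_mT^C\|f_B\|_\infty$. Both sides of \eqref{eq_dual} are invariant under conjugation of $B$, so it is enough to bound $f_B$ on a maximal torus.

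We use Kostant's theorem \cite{Kos}: the enveloping algebra is the tensor product of its centre with the symmetrised harmonic polynomials, and an irreducible module occurs among the latter only in degrees not exceeding the height of its highest weight. Hence each block $B_\nu$ is the image of an element of $\mathcal U_j$, with $j\le Cm$.

For $t$ in the torus, let $\chi_u(t)=\tr_{V_\nu}(ut)$ and $\delta(t)=\prod_\alpha(1-t^\alpha)$, the product being over all roots. We claim that, for $u\in\mathcal U_j$, the frequencies of $\delta^{j+1}\chi_u$ lie within $C(j+1)$ of the Weyl orbit of $\nu$. For $j=0$ this is Weyl's character formula. The inductive step follows from the classical identities
$$
\chi_{Xu}=\partial_X\chi_u,\qquad(1-t^\alpha)\chi_{X_\alpha u}=t^\alpha\chi_{[u,X_\alpha]},
$$
where $X$ is tangent to the torus and $X_\alpha$ is a root vector.

Identify the weight lattice with $\mathbb Z^r$. By the claim, each coordinate of the frequencies of $\delta^{j+1}f_B$ takes at most $Cm$ values, all of modulus at most $C(T+m)$. A product of one-variable Lagrange polynomials, of total degree at most $Cm$, therefore isolates any one Fourier coefficient. So each coefficient of $\delta^{j+1}f_B$ is bounded by $C_mT^{Cm}$ times the derivatives of $f_B$ of order at most $Cm$ at the identity.

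It remains to divide by the at most $Cm$ factors $1-t^\alpha$ of $\delta^{j+1}$. Each quotient is a trigonometric polynomial of degree at most $C(T+m)$, whose coefficients are partial sums of the previous ones. So each division multiplies the $\ell^1$-norm of the coefficients by at most $C(T+m)$. This proves \eqref{eq_dual}.\qed

\end{document}
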